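# Uniqueness of equilibrium crystals for arbitrary surface tensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Wulff shape minimizes anisotropic surface energy at fixed volume. Delgadino, Maggi, Mihaila and Neumayer conjectured that, for every convex surface tension, there are no other equilibria apart from unions of Wulff shapes. In dimension three and higher, the uniqueness theorems known to us require a smooth tension, which excludes faceted crystals. We prove the conjecture for Lipschitz domains, in every dimension and for every convex tension. We also prove that the Wulff shape is the only local minimizer among all sets of finite perimeter. Both proofs measure curvature against shifted Wulff shapes, a comparison that we phrase in terms of generalized conjugacy. The resulting estimates contain no ellipticity constant and therefore pass to nonsmooth limits.

## 1 Introduction

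### 1.1 Motivation

The surface energy of a crystal $E\subset\mathbb R^n$ is
$$P_F(E)=\int_{\partial^*E}F(\nu_E)\,d\mathcal H^{n-1},$$
where the surface tension $F$ is convex and positively one-homogeneous. Its minimizers at fixed volume are the homothetic copies of the Wulff shape $W$, the convex body with support function $F$ [18, 10]. For a faceted crystal, $W$ is a polytope and $F$ is neither differentiable nor elliptic. The question is whether other equilibria exist, and in particular metastable ones.

For the Euclidean tension this is the subject of Alexandrov's theorem, which Delgadino and Maggi [5] extended to sets of finite perimeter. He, Li, Ma and Ge [11] treated smooth elliptic tensions and smooth boundaries. De Rosa, Kolasiński and Santilli [8] treated elliptic tensions of class $C^{2,\alpha}$ and sets of finite perimeter with $\mathcal H^{n-1}(\overline{\partial^*E}\setminus\partial^*E)=0$.

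Less is known without smoothness of $F$. Morgan [16] settled the planar problem for curves. Delgadino, Maggi, Mihaila and Neumayer [6] conjectured uniqueness of critical points for every convex $F$. They proved it for limits of smooth, almost critical sets of elliptic tensions $F_k\to F$, under a rate condition tied to the degenerating ellipticity constants. To our knowledge, for general $F$ and $n\ge3$ the problem has remained open both for Lipschitz domains and for local minimizers.

We phrase part of our argument in the language of Laude, Themelis and Patrinos [13]. They replace quadratic bounds by bounds in terms of *shifts* of a reference function $\phi$. They show that the dual of such a bound is a bound relative to $\phi^*$, and they study the gap between local subgradients and globally supporting shifts. The analogous conjugate pair here is formed by the indicator of $W$ and $F$. A supporting shift of $tW$ bounds curvature relative to $D^2F$ by exactly $1/t$, however degenerate $F$ is. Criticality then forces almost every normal to generate a supporting shift of the largest possible size.

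We make two contributions, valid for all $n\ge2$ and all convex tensions, even or not.

1. A bounded Lipschitz open set is critical at fixed volume if and only if it is a finite union of separated Wulff shapes of equal size (Theorem 4.7).
2. A set of finite perimeter is a local minimizer at fixed volume if and only if it is a Wulff shape (Theorem 4.8).

The two results share the scheme
$$
\left.\begin{array}{r}\text{critical and Lipschitz}\\ \text{local minimizer}\end{array}\right\}
\Rightarrow\text{slope-critical}\Rightarrow\text{no conjugacy gap}\Rightarrow\text{union of Wulff shapes}.
$$
Along the way we obtain a compactness theorem with no rate condition (Corollary 4.2). We do not settle the conjecture of [6] for critical points with arbitrary non-Lipschitz boundary.

Several ingredients are borrowed. Integration along normal rays is due to Montiel and Ros [15], and to [11] in the anisotropic case. Julin and Niinikoski [12] used volumes of parallel sets to detect unions of balls. Our penalized problem is modeled on [1, 4], and Cahn–Hoffman fields are standard in the crystalline literature [2]. The step that makes the nonsmooth case accessible is the passage from criticality to almost critical sets for elliptic tensions (Propositions 3.4 and 4.5).

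### 1.2 Paper organization

Section 2 develops conjugacy with respect to shifted Wulff shapes. Section 3 reduces both notions of equilibrium to a single variational inequality. Section 4 proves the uniqueness theorems. Section 5 gives two examples that delimit the argument, and Section 6 concludes.

### 1.3 Preliminaries and notation

Throughout, $n\ge2$. We write $|G|$ for Lebesgue measure, $\partial^*G$ for the reduced boundary and $\nu_G$ for the outer unit normal; see [14]. Surface integrals are taken with respect to $\mathcal H^{n-1}$. For a set of locally finite perimeter, $\partial G$ is the support of its perimeter measure. For Lipschitz open sets, and for the open representatives in Fact 4.3, this is the topological boundary.

A *tension* is a convex, positively one-homogeneous $F:\mathbb R^n\to[0,\infty)$ that is positive away from the origin. Its Wulff shape and the associated gauge are
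$$W=\{z: z\cdot\nu\le F(\nu)\ \ \forall\nu\},\qquad \gamma(x)=\min\{t\ge0:x\in tW\}.$$
Thus $0\in\operatorname{int}W$ and $\partial F(\nu)=\{z\in W:z\cdot\nu=F(\nu)\}$. *A Wulff shape* is any set $c+rW$ with $r>0$. We use $P_F(W)=n|W|$, the Wulff inequality
$$P_F(G)\ge n|W|^{1/n}|G|^{(n-1)/n},$$
and submodularity, which also holds relative to any open set:
$$P_F(G\cup G')+P_F(G\cap G')\le P_F(G)+P_F(G').$$

A tension is *elliptic* if it is smooth away from $0$ and $D^2F(\nu)$ is positive definite on $\nu^\perp$. For every tension $F$ and every $\delta>0$ there is an elliptic $F'$ with $F\le F'\le(1+\delta)F$ [17, Section 3.4].

## 2 Generalized conjugacy

In this section $F$ is elliptic and $G$ is a bounded open set with topological boundary $\partial G$. We use the shift coupling $\Phi(x,y)=-\gamma(y-x)$. Let $\iota$ equal $0$ outside $G$ and $+\infty$ in $G$. Its $\Phi$-conjugate is $-\rho$, where
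$$\rho(x)=\min_{y\notin G}\gamma(y-x).$$
For $t>0$, we have $\rho(x)\ge t$ exactly when $x+t\operatorname{int}W\subset G$.

**Definition 2.1 (contact points and hulls).** A point $y\in\partial G$ is a *contact point* if $\gamma(y-x)=\rho(x)$ for some $x\in G$. That is, $x$ is a $\Phi$-subgradient of $\iota$ at $y$. For $s>0$, the *$s$-hull* of $G$ is
$$O_s(G)=\{\rho\ge s\}+sW.$$

The hull plays the role of a biconjugate, and we call $G\setminus O_s(G)$ the *conjugacy gap*.

Let $\mathcal R$ be the set of points near which $\partial G$ is a $C^2$ hypersurface with $G$ on one side. We say that $G$ has *regular contact* if every contact point belongs to $\mathcal R$. For $y\in\mathcal R$, let $S(y)$ be the Weingarten map, with the sign that makes it positive on balls. The map $D^2F(\nu_G)S$ acts on the tangent space and has real eigenvalues $\kappa_1,\dots,\kappa_{n-1}$. Their sum $H$ is the anisotropic mean curvature. Put
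$$\zeta(y,t)=y-t\nabla F(\nu_G(y)),\qquad \tau(y)=\sup\{t\ge0:\rho(\zeta(y,t))\ge t\}.$$

The next lemma is the counterpart for sets of the formula in [13, Section 3.3] that expresses $\Phi$-subgradients through ordinary subgradients and $\nabla\phi^*$.

**Lemma 2.2.** *Suppose that $G$ has regular contact, and let $\mathcal N=\{(y,t):y\in\mathcal R,\ 0<t\le\tau(y)\}$.*

1. *We have $\zeta(\mathcal N)=G$, and $\rho(\zeta(y,t))=t$ on $\mathcal N$.*
2. *On $\mathcal N$, we have $t\kappa_i(y)\le1$ for all $i$.*
3. *For every Borel set $A\subset\mathcal N$,*
$$|\zeta(A)|\le\int_A F(\nu_G)\Big(1-\frac{tH}{n-1}\Big)_+^{n-1}dt\,d\mathcal H^{n-1}.\tag{2.1}$$

*Proof.*

"1" Write $z=\nabla F(\nu_G(y))\in\partial W$. The open sets $y+t(\operatorname{int}W-z)$ increase with $t$ and have $y$ on their boundary. They therefore lie in $G$ for all $0<t\le\tau(y)$, and $\rho(\zeta(y,t))=t$ for those $t$. This description also shows that $\tau$ is upper semicontinuous on $\mathcal R$.

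Conversely, let $x\in G$, put $t=\rho(x)$, and choose $y\in\partial G$ with $\gamma(y-x)=t$. Then $y\in\mathcal R$, and $x+tW$ is tangent to $\partial G$ at $y$ from inside. The point of $\partial W$ with normal $\nu$ is $\nabla F(\nu)$. Hence $x=\zeta(y,t)$ and $t\le\tau(y)$.

"2" At its point with unit normal $\nu$, the body $tW$ has Weingarten map $(tD^2F(\nu)|_{\nu^\perp})^{-1}$. Interior tangency gives $S\le(tD^2F(\nu)|_{\nu^\perp})^{-1}$, which is the claim.

"3" The tangential derivative of $\zeta$ is $I-tD^2F(\nu_G)S$, and the normal component of $\partial_t\zeta$ is $-F(\nu_G)$. The Jacobian is thus $F(\nu_G)\prod_i(1-t\kappa_i)$. Its factors are nonnegative by assertion 2. The area formula and the arithmetic–geometric mean inequality give (2.1). ∎

## 3 Notions of equilibrium

### 3.1 Standing assumptions

From now on $F$ is an arbitrary tension and $P=P_F$. The set $E$ has finite perimeter and $0<|E|<\infty$. We put
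$$\lambda=\frac{(n-1)P(E)}{n|E|},\qquad d=\operatorname{dist}(\cdot,\partial E),\qquad N_\varepsilon=\{d<\varepsilon\}.$$

### 3.2 Critical points and local minimizers

The notion of criticality below is that of [6]. It uses one-sided derivatives because $F$ need not be differentiable.

**Definition 3.1.**

1. A bounded set $E$ is *critical* if $\frac{d}{dt}\big|_{t=0^+}P(f_t(E))\ge0$ for every smooth family of diffeomorphisms $f_t$ with $f_0=\mathrm{id}$ and $|f_t(E)|=|E|$.
2. A set $E$ is a *local minimizer* if there is $\delta_0>0$ such that $P(E)\le P(G)$ whenever $|G|=|E|$ and $|G\triangle E|\le\delta_0$.

Let $X=\partial_tf_t|_{t=0}$, and let $F'(\nu;\cdot)$ be the directional derivative of $F$. The change of variables formula gives
$$\frac{d}{dt}\Big|_{t=0^+}P(f_t(E))=\int_{\partial^*E}F'(\nu_E;LX),\qquad LX=(\operatorname{div}X)\nu_E-(DX)^{\mathsf T}\nu_E .$$
Given $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$, take $f_t=s(t)(\mathrm{id}+tX)$, where the scalar $s(t)$ restores the volume. We find that a critical set satisfies
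$$\int_{\partial^*E}F'(\nu_E;LX)\ge\lambda\int_{\partial^*E}X\cdot\nu_E .\tag{3.1}$$

### 3.3 Slope-critical sets

The following condition says that moving the boundary by $\varepsilon$, in any manner, lowers $P-\lambda|\cdot|$ by at most $o(\varepsilon)$.

**Definition 3.2.** The set $E$ is *slope-critical* if there are $\delta>0$, $C_0\ge0$ and a bounded Borel function $e\ge0$ such that $\int_{N_\varepsilon}e=o(\varepsilon)$ as $\varepsilon\to0$, and
$$P(G)-\lambda|G|\ \ge\ P(E)-\lambda|E|-\int_{G\triangle E}e-C_0|G\triangle E|^2\tag{3.2}$$
whenever $|G\triangle E|\le\delta$.

This property is preserved by dilations.

**Proposition 3.3.** *A local minimizer is slope-critical. Moreover, for $|G\triangle E|$ small enough,*
$$P(G)\ge P(E)\,(|G|/|E|)^{(n-1)/n}.\tag{3.3}$$

*Proof.* Choose $s$ with $|sG|=|E|$. Then
$$|sG\triangle E|\le s^n|G\triangle E|+|sE\triangle E|\le\delta_0$$
if $|G\triangle E|$ is small. Hence $P(sG)\ge P(E)$, which is (3.3). A second-order expansion of its right-hand side gives (3.2) with $e=0$. ∎

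**Proposition 3.4.** *A critical bounded Lipschitz open set $E$ is slope-critical.*

*Proof.* We construct a vector field on $\partial E$, extend it in charts, and glue the extensions.

*Step 1: a field on the boundary.* The functional $\Psi(Y)=\int_{\partial E}F'(\nu_E;Y)$ is sublinear and continuous on $L^1(\partial E;\mathbb R^n)$. Applying (3.1) to $\pm X$ shows that $LX\mapsto\lambda\int_{\partial E}X\cdot\nu_E$ is a well-defined linear functional dominated by $\Psi$. By the Hahn–Banach theorem there is $z\in L^\infty(\partial E;\mathbb R^n)$ with $\int_{\partial E} z\cdot Y\le\Psi(Y)$ for all $Y$, and
$$\int_{\partial E}z\cdot LX=\lambda\int_{\partial E}X\cdot\nu_E\qquad\forall X\in C_c^\infty.\tag{3.4}$$
Testing the inequality with $Y=v\mathbf 1_A$, for Borel sets $A$ and countably many vectors $v$, gives $z\in\partial F(\nu_E)$ almost everywhere.

*Step 2: extension in a chart.* In suitable orthonormal coordinates, let $Q=B'\times(-h,h)$ be a cylinder in which $E=\{x_n<f(x')\}$. Here $f$ is Lipschitz and $|f|<h/2$. Define on $Q$
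$$Z_Q(x)=z(x',f(x'))=:(z'(x'),z_n(x')).$$
In (3.4), take $X$ supported in $Q$ and equal to $\varphi(x')e_n$ near the graph. Since $\nu_E\,d\mathcal H^{n-1}=(-\nabla f,1)\,dx'$, we obtain
$$-\int z'\cdot\nabla\varphi\,dx'=\lambda\int\varphi\,dx'.$$
This extends to Lipschitz $\varphi$ with compact support. Thus $Z_Q\in W$ almost everywhere and $\operatorname{div}Z_Q=\lambda$ in $Q$.

For $\chi\in C_c^\infty(Q)$, use the test function $\varphi(x')=\int_{-h}^{f(x')}\chi\,dx_n$. Its gradient is $\int_{-h}^{f}\nabla'\chi\,dx_n+\chi(x',f)\nabla f$. It follows that
$$\int_E\operatorname{div}(\chi Z_Q)=\int\chi(x',f)\,(z_n-z'\cdot\nabla f)\,dx'=\int_{\partial E}\chi F(\nu_E).\tag{3.5}$$

*Step 3: gluing.* Cover $\partial E$ by finitely many such cylinders $Q_j$. Choose $0\le\chi_j\in C_c^\infty(Q_j)$ with $\sum_j\chi_j\le1$, and with equality near $\partial E$. Set $Z=\sum_j\chi_jZ_{Q_j}$.

The field $Z$ has compact support and bounded divergence. It takes values in $W$, because $W$ is convex and contains $0$. Mollifying $Z$ therefore gives $\int_G\operatorname{div}Z\le P(G)$ for every $G$ of finite perimeter. By (3.5), equality holds for $G=E$. Subtracting yields (3.2) with $C_0=0$ and $e=|\operatorname{div}Z-\lambda|$.

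*Step 4: the error near the boundary.* Given $\eta>0$, choose a uniformly continuous field $\tilde z$ on $\mathbb R^n$ with $\int_{\partial E}|z-\tilde z|\le\eta$. For small $\varepsilon$ we have $\sum_j\chi_j=1$ and $\sum_j\nabla\chi_j=0$ on $N_\varepsilon$. Hence
$$\operatorname{div}Z-\lambda=\sum_j\nabla\chi_j\cdot(Z_{Q_j}-\tilde z)\quad\text{on }N_\varepsilon .$$
In the $j$th chart, points of $N_\varepsilon\cap\operatorname{supp}\chi_j$ satisfy $|x_n-f(x')|\le C\varepsilon$. By Fubini's theorem,
$$\frac1\varepsilon\int_{N_\varepsilon}e\le C\eta+C\sup_{|x-y|\le C\varepsilon}|\tilde z(x)-\tilde z(y)|,$$
with $C$ independent of $\tilde z$ and $\varepsilon$. Let $\varepsilon\to0$ and then $\eta\to0$. ∎

## 4 Rigidity of equilibria

### 4.1 Closing the conjugacy gap

The main result of this subsection is a compactness theorem that does not involve the ellipticity of the approximating tensions.

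**Theorem 4.1.** *Let $F_k$ be elliptic tensions with $F\le F_k\le(1+\delta_k)F$ and $\delta_k\to0$. Let $G_k$ be open sets of finite perimeter, contained in a fixed ball, with regular contact relative to $F_k$. Suppose that $|G_k\triangle E|\to0$ and*
$$\limsup_kP_{F_k}(G_k)\le n|E|,\qquad\int_{\mathcal R_k}(n-1-H_k)_+^{\,n-1}\to0.\tag{4.1}$$
*Then $E$ is, up to a null set, a finite union of translates of $W$ with disjoint interiors.*

*Proof.* We attach the index $k$ to the objects of Section 2. Put
$$\mu_k=F_k(\nu_{G_k})\,\mathcal H^{n-1}\llcorner\mathcal R_k,\qquad h_k=(n-1-H_k)_+.$$
Since the $G_k$ lie in a fixed ball and $W\subset W_k$, we have $\tau_k\le T$ for some $T$ independent of $k$. For $0\le t\le T$,
$$\Big(1-\frac{tH_k}{n-1}\Big)_+^{n-1}\le\big((1-t)_++Th_k\big)^{n-1}\le(1-t)_+^{n-1}+C(h_k+h_k^{n-1}).$$
By (4.1) and Hölder's inequality, the integral of the last term tends to zero. Lemma 2.2 gives
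$$|\zeta_k(A)|\le\int_A(1-t)_+^{n-1}\,dt\,d\mu_k+o(1),\tag{4.2}$$
uniformly over Borel sets $A\subset\mathcal N_k$.

*Step 1: superlevel sets.* Fix $s\in(0,1)$. Apply (4.2) to $\mathcal N_k\cap\{t\ge s\}$, and use $\mu_k(\mathcal R_k)\le n|E|+o(1)$. This gives
$$\limsup_k|\{\rho_k\ge s\}|\le(1-s)^n|E|.\tag{4.3}$$

*Step 2: the gap vanishes.* Let $m_k=\mu_k(\{\tau_k<s\})$. Applying (4.2) to all of $\mathcal N_k$ gives
$$|G_k|\le\frac{\mu_k(\mathcal R_k)}n-\frac{(1-s)^n}{n}m_k+o(1).$$
Since $|G_k|\to|E|$, it follows that $m_k\to0$.

If $\tau_k(y)\ge s$ and $0<t\le\tau_k(y)$, then $\zeta_k(y,t)\in O_s(G_k)$. For $t\ge s$ this is immediate. For $t<s$ it follows from
$$\zeta_k(y,t)=\zeta_k(y,s)+(s-t)\nabla F_k(\nu_{G_k}(y)).$$
The gap is therefore covered by rays with $\tau_k<s$, and (4.2) yields
$$|G_k\setminus O_s(G_k)|\le m_k/n+o(1)\to0 .$$

*Step 3: the centers.* Choose $s_k\to1$ so slowly that $|G_k\setminus O_{s_k}(G_k)|\to0$. The compact sets $K_k=\{\rho_k\ge s_k\}$ are nonempty for large $k$. Along a subsequence they converge in the Hausdorff metric to a compact set $K$. Then $O_{s_k}(G_k)=K_k+s_kW_k$ converges to $K+W$, so
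$$|E\setminus(K+W)|=0.\tag{4.4}$$

For $0<r<r'<1$ and large $k$,
$$K+rW\subset K_k+(s_k-1+r')W_k\subset\{\rho_k\ge1-r'\}.$$
Using (4.3) and letting $r'\downarrow r$, we obtain $|K+rW|\le r^n|E|$.

If $K$ contains $N$ distinct points, taking $r$ small shows that $N|W|\le|E|$. Hence $K$ is finite, and by (4.4),
$$\#K\,|W|\le|E|\le|K+W|\le\#K\,|W|.$$
Equality holds throughout, which proves the claim. ∎

**Corollary 4.2.** *Let $F_k$ be as above. Let $G_k$ be $C^2$ open sets in a fixed ball, with bounded perimeters and $|G_k\triangle E|\to0$. If*
$$\int_{\partial G_k}|H_k-(n-1)|^{n-1}\to0,$$
*then the conclusion of Theorem 4.1 holds.*

*Proof.* The first variation under dilations gives
$$(n-1)P_{F_k}(G_k)=\int_{\partial G_k}H_k\,x\cdot\nu_{G_k}=(n-1)\,n|G_k|+o(1).$$
Thus (4.1) holds. ∎

### 4.2 Elliptic approximation

A set $G$ of locally finite perimeter is a *$(\Lambda,r_0)$-minimizer* of $P_F$ if
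$$P_F(G;B)\le P_F(G';B)+\Lambda|G\triangle G'|$$
whenever $B$ is a ball of radius $r_0$ and $G\triangle G'\Subset B$. It is an *entire minimizer* if this holds with $\Lambda=0$ for every $r_0$. We use the following standard results.

**Fact 4.3.** *Let $G$ be a $(\Lambda,r_0)$-minimizer of $P_F$, where $m|\nu|\le F(\nu)\le M|\nu|$.*

1. *There are $c,r_1>0$, depending only on $n,m,M,\Lambda,r_0$, such that for $y\in\partial G$ and $r\le r_1$,*
$$\min\{|B_r(y)\cap G|,\,|B_r(y)\setminus G|\}\ge cr^n,\qquad cr^{n-1}\le\mathcal H^{n-1}(\partial G\cap B_r(y))\le r^{n-1}/c .$$
*Moreover, $\mathcal H^{n-1}(\partial G\setminus\partial^*G)=0$, and $G$ is equivalent to an open set with topological boundary $\partial G$.*
2. *Suppose $F$ is elliptic, $y\in\partial G$ and $r_j\to0$. Then a subsequence of $(G-y)/r_j$ converges in $L^1_{\rm loc}$ to an entire minimizer whose boundary contains $0$. If one such limit is a half-space, then $\partial G$ is a $C^{1,\alpha}$ hypersurface near $y$, with $G$ on one side.*

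For assertion 1 see [14, Chapters 16 and 21] and [7, Section 2]; the comparison argument uses only the bounds $m$ and $M$. For assertion 2 see [3, 7, 9].

The next consequence of the strong maximum principle is familiar for even tensions. We include a proof that does not use symmetry.

**Lemma 4.4.** *If $F$ is elliptic and $G$ is a bounded $(\Lambda,r_0)$-minimizer, then $\partial G$ is $C^{1,\alpha}$ near every contact point.*

*Proof.* Let $\Pi=\{x_n<0\}$.

*Step 1.* We show that if an entire minimizer $V$ contains $\Pi$, then $\partial V$ either contains $\partial\Pi$ or is disjoint from it.

Suppose some point of $\partial\Pi$ is not in $\partial V$. After a translation, $B_{2r}(0)\subset V$ for some $r>0$. For $R>r$ set
$$\varphi(x')=\eta\big(e^{-a|x'|^2}-e^{-aR^2}\big),\qquad U=\{x_n<\varphi(x')\},\qquad Y(x)=\nabla F(-\nabla\varphi(x'),1).$$
Choose $a$ large and then $\eta>0$ small. By ellipticity, $\operatorname{div}Y<0$ for $r\le|x'|\le R$, and also $\varphi<r$. The set $U\setminus V$ is bounded and lies over this annulus.

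We take perimeters in a large ball. Minimality of $V$ against $V\cup U$, together with submodularity, gives $P_F(U\cap V)\le P_F(U)$. Since $Y\in W$ and $Y\cdot\nu_U=F(\nu_U)$,
$$0\le P_F(U)-P_F(U\cap V)\le\int_{U\setminus V}\operatorname{div}Y .$$
Thus $|U\setminus V|=0$, and no point $(x',0)$ with $|x'|<R$ lies in $\partial V$. As $R$ is arbitrary, the claim follows.

*Step 2.* Let $V$ be a blow-up of $G$ at a contact point. It contains a half-space, which we may take to be $\Pi$, and $0\in\partial V$. By Step 1, $\partial\Pi\subset\partial V$.

Almost every point of $\partial\Pi$ therefore belongs to $\partial^*V$, and at such a point $A=V\setminus\Pi$ has density zero. Consequently $P_F(V)=P_F(\Pi)+P_F(A)$ in every ball. For a compact perturbation $A'$ of $A$ we obtain, in a large ball,
$$P_F(\Pi)+P_F(A)=P_F(V)\le P_F(A'\cup\Pi)\le P_F(A')+P_F(\Pi).$$
So $A$ is an entire minimizer. Its complement is an entire minimizer for the tension $F(-\,\cdot)$ and contains $\Pi$.

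By Fact 4.3, $\partial A$ contains no point where $A$ has density zero. Hence it does not contain $\partial\Pi$, and by Step 1 it is disjoint from $\partial\Pi$. It follows that $V=\Pi$ near $0$. A diagonal sequence of blow-ups of $G$ then converges to $\Pi$, and Fact 4.3 applies. ∎

**Proposition 4.5.** *Let $E$ be slope-critical with $\lambda=n-1$. Then there are $F_k$ and $G_k$ satisfying the hypotheses of Theorem 4.1.*

*Proof.* By (3.2), $E$ is an almost minimizer in the sense of Fact 4.3. We take its open representative. The density estimates and $|E|<\infty$ show that $E$ is bounded. They also show that $|N_\varepsilon|\le C\varepsilon$ for small $\varepsilon$.

Fix $\Lambda=\lambda+\|e\|_\infty+2C_0\delta+1$. For small $\varepsilon>0$, choose an elliptic tension $F_\varepsilon$ with $F\le F_\varepsilon\le(1+\varepsilon^2)F$, and put $\psi=\Lambda\min\{d/\varepsilon,1\}$. Let $G=G_\varepsilon$ minimize
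$$J(G)=P_{F_\varepsilon}(G)-\lambda|G|+\int_{G\triangle E}\psi\qquad\text{subject to }|G\triangle E|\le\delta .$$
A minimizer exists by compactness in $L^1_{\rm loc}$ and Fatou's lemma, because $\psi\ge\lambda$ outside a bounded set.

*Step 1: energy estimates.* From $J(G)\le J(E)$ and (3.2),
$$\int_{G\triangle E}\psi\le\int_{G\triangle E}e+C_0|G\triangle E|^2+\varepsilon^2P(E).$$
Let $b=|(G\triangle E)\setminus N_\varepsilon|\le\delta$. Then $|G\triangle E|^2\le2\delta b+O(\varepsilon^2)$, so
$$\Lambda b+\int_{(G\triangle E)\cap N_\varepsilon}\psi\le(\Lambda-1)b+o(\varepsilon).$$
It follows that
$$\int_{G\triangle E}\psi=o(\varepsilon),\qquad|G\triangle E|=O(\varepsilon).\tag{4.5}$$
Using $J(G)\le J(E)$ again,
$$P_{F_\varepsilon}(G)\le P(E)+O(\varepsilon)=n|E|+O(\varepsilon).$$

*Step 2: regular contact.* By (4.5), the constraint is inactive for perturbations in balls of a fixed small radius $r_0$. Up to a constant, $J(G)=P_{F_\varepsilon}(G)-\int_Gg$, where
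$$g=\lambda+\psi\ \text{ in }E,\qquad g=\lambda-\psi\ \text{ outside }E.$$
The function $g$ is Lipschitz, and $|g|\le\lambda+\Lambda$. Thus $G$ is a $(\lambda+\Lambda,r_0)$-minimizer of $P_{F_\varepsilon}$, and its density estimates are uniform in $\varepsilon$. We take its open representative.

A point of $\partial G$ at distance more than $r_1$ from $E$ would give $|G\setminus E|\ge cr_1^n$, contradicting (4.5). Hence the sets $G_\varepsilon$ lie in a fixed ball.

By Lemma 4.4, $\partial G$ is $C^{1,\alpha}$ near each contact point. There it satisfies the Euler–Lagrange equation $H=g$ weakly. Since $g$ is Lipschitz, Schauder theory makes it $C^{2,\alpha}$. Thus $G$ has regular contact, and $|H-\lambda|=\psi$ on $\mathcal R$.

*Step 3: the curvature converges.* Fix $\eta\in(0,1)$ and put $r=\eta\varepsilon/2$. Take a maximal disjoint family of balls of radius $r$ centered on $\partial G\cap\{d\ge\eta\varepsilon\}$.

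Each ball lies entirely in $E$ or entirely in its complement. It therefore meets $G\triangle E$ in volume at least $cr^n$. Moreover, $\psi\ge\Lambda\eta/2$ on it. By (4.5), the number of balls is at most $o(\varepsilon)/(\eta r^n)$. The doubled balls cover $\partial G\cap\{d\ge\eta\varepsilon\}$, so
$$\mathcal H^{n-1}(\partial G\cap\{d\ge\eta\varepsilon\})\le C\,\frac{o(\varepsilon)}{\eta^2\varepsilon}\to0 .$$
On the rest of $\partial G$ we have $\psi\le\Lambda\eta$. Letting $\varepsilon\to0$ and then $\eta\to0$ gives $\int_{\partial G}\psi^{n-1}\to0$. Any sequence $\varepsilon_k\to0$ now satisfies (4.1). ∎

### 4.3 Uniqueness theorems

**Corollary 4.6.** *A slope-critical set is, up to a null set, a union of finitely many Wulff shapes $W_1,\dots,W_N$ of equal size with disjoint interiors. Moreover,*
$$P(E)=\sum_iP(W_i).\tag{4.6}$$

*Proof.* Dilate $E$ so that $\lambda=n-1$, and apply Proposition 4.5 and Theorem 4.1. Then $P(E)=n|E|=nN|W|=NP(W)$. ∎

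**Theorem 4.7 (critical Lipschitz domains).** *Let $F$ be any tension, and let $E$ be a nonempty bounded Lipschitz open set. The following are equivalent:*

- *(a) $E$ is critical;*
- *(b) $E$ is slope-critical;*
- *(c) $E$ is the interior of a finite union of pairwise disjoint Wulff shapes of equal size.*

*In particular, a connected critical Lipschitz domain is the interior of a Wulff shape.*

*Proof.*

"(a) ⇒ (b)" This is Proposition 3.4.

"(b) ⇒ (c)" By Corollary 4.6, $\overline E=\bigcup_iW_i$. Almost every point of $\partial E$ lies on some $\partial W_i$ and has the same normal there. Hence
$$P(E)\le\sum_i\int_{\partial W_i\setminus E}F(\nu_{W_i}).$$
Comparison with (4.6) gives $\mathcal H^{n-1}(\partial W_i\cap E)=0$ for every $i$. So each $\mathbf 1_{W_i}$ is almost everywhere constant on each component of $E$.

Since $E=\operatorname{int}\overline E$, the components are exactly the sets $\operatorname{int}W_i$. Distinct components of a Lipschitz open set have disjoint closures, which proves (c).

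"(c) ⇒ (a)" By the Wulff inequality,
$$P(f_t(E))\ge\sum_iP(W_i)\big(|f_t(W_i)|/|W_i|\big)^{(n-1)/n},$$
with equality at $t=0$. The $W_i$ have equal size and the total volume is constant. The right-hand side therefore has derivative zero at $t=0$. ∎

**Theorem 4.8 (local minimizers).** *Let $F$ be any tension, and let $E$ have finite perimeter and finite positive volume. The following are equivalent:*

- *(a) $E$ is a local minimizer;*
- *(b) $E$ is a Wulff shape, up to a null set.*

*Proof.*

"(b) ⇒ (a)" This is the Wulff inequality.

"(a) ⇒ (b)" By Proposition 3.3, Corollary 4.6 applies. Suppose $N\ge2$. Form $G$ by shrinking $W_1$ about an interior point to volume $a|W_1|$, with $a<1$ close to $1$. Put $\theta=(n-1)/n$. Then
$$P(G)\le(N-1+a^\theta)P(W_1),\qquad|G|=(N-1+a)|W_1|.$$
Equations (3.3) and (4.6) give
$$\frac{N-1+a^\theta}{N}\ge\Big(\frac{N-1+a}{N}\Big)^{\theta}.$$
This contradicts the strict concavity of $s\mapsto s^\theta$. Hence $N=1$. ∎

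## 5 Gaps between the notions of criticality

For a differentiable tension, (3.1) is linear in $X$ and can be checked in small balls. This fails for crystals, which is why the field $z$ in Proposition 3.4 has to be chosen globally before passing to charts.

**Example 5.1 (criticality is not local).** Let $n=2$, $F(\nu)=|\nu_1|+|\nu_2|$ and $E=(0,2)\times(0,4)$. Then $W=[-1,1]^2$ and $\lambda=3/4$. In every ball of radius $1/2$, the set $E$ coincides almost everywhere with a translate of $\frac43W$, whose multiplier is also $3/4$. Thus (3.1) holds for every $X$ supported in such a ball. However, $E$ is not critical, by Theorem 4.7.

Without the Lipschitz assumption, criticality does not imply slope-criticality.

**Example 5.2 (tangent discs).** Let $F$ be Euclidean, and let $E$ be the union of two tangent unit discs. This set is critical. Filling its two cusps up to distance $r$ from the tangency point lowers the perimeter by $4r+O(r^2)$ and adds area $O(r^3)$. Therefore (3.2) fails. The set agrees with the conjecture of [6], but Proposition 3.4 cannot extend to it.

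## 6 Conclusion

For every convex surface tension and in every dimension, the critical Lipschitz domains are exactly the finite unions of separated Wulff shapes of equal size. The only local minimizers among sets of finite perimeter are single Wulff shapes. The argument combines a curvature bound by shifted Wulff shapes, which is independent of ellipticity, with an approximation of equilibria by almost critical sets of elliptic tensions.

For nonsmooth tensions, critical points among arbitrary sets of finite perimeter are not covered. Example 5.2 shows that treating them requires a replacement for (3.2) that permits self-contact.
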